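\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{-1,1\}^n}

\title{Optimal constants in the Eldan--Gross and\\ Kahn--Kalai--Linial inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal leading constants in several inequalities between the boundary, the variance and the influences of a Boolean function. Writing $h_f$ for the sensitivity and $M(f)=\sum_i\Inf_i(f)^2$, we
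\begin{enumerate}
\item Sharpen the Eldan--Gross inequality to
\[
\E\sqrt{h_f}\ge(1-o(1))\,\Var(f)\sqrt{\ln\max\Big\{\frac1{\Var(f)},\frac{\Var(f)}{M(f)}\Big\}}\qquad\text{as }\Var(f)\to0 .
\]
Unions of Hamming balls attain the constant $1$. We also find the optimal constants for the inner and outer boundaries.
\item Prove the asymptotic form of a conjecture of Falik and Samorodnitsky, with no restriction on the variance. It follows that some influence is at least $(\frac12-o(1))\Var(f)\frac{\log_2n}{n}$, which is the Kahn--Kalai--Linial theorem with its optimal constant. We obtain the optimal leading constant in Talagrand's influence inequality as well.
\item Show that, at every variance, the $\ell^2$ norm of the influences in the Eldan--Gross inequality can be replaced by the weak $\ell^2$ norm.
\end{enumerate}
The main proofs reveal the coordinates one at a time under a tilted measure.
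\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\mu$ be the uniform measure on $\cube$, and let $f:\cube\to\{-1,1\}$ be non-constant. A coordinate $i$ is \emph{pivotal} at $x$ if flipping it changes the value of $f$. The influence $\Inf_i(f)$ is the probability that $i$ is pivotal, and the sensitivity $h_f(x)$ is the number of pivotal coordinates at $x$. We write
\[
I(f)=\sum_i\Inf_i(f)=\E h_f,\qquad M(f)=\sum_i\Inf_i(f)^2 .
\]
Kahn, Kalai and Linial (KKL) \cite{KKL} proved that $\max_i\Inf_i(f)\ge c\,\Var(f)\ln n/n$, and Talagrand \cite{Tal94} refined this to
\begin{equation}\label{eq:tal}
\Var(f)\le C\sum_i\frac{\Inf_i(f)}{1+\ln(1/\Inf_i(f))}.
\end{equation}
Talagrand also introduced the surface area $\E\sqrt{h_f}$ and bounded it below by $c\,\Var(f)\sqrt{\ln(e/\Var(f))}$ \cite{Tal93}. In \cite{Tal97} he conjectured a bound on the surface area which also captures the logarithmic gain of KKL. Eldan and Gross proved it.

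\begin{thm}[\cite{EG}]\label{thm:EG}
There is a universal $c>0$ such that $\E\sqrt{h_f}\ge c\,\Var(f)\sqrt{\ln(2+e/M(f))}$.
\end{thm}

Their paper also treats the moments $\E h_f^p$ for $1/2\le p<1$. Shorter proofs were found by van Handel \cite{vH}, by Eldan, Kindler, Lifshitz and Minzer \cite{EKLM}, and by Ivanisvili and Zhang \cite{IZ}. The method of \cite{EKLM} also handles the inner and outer sensitivities
\[
h_f^+=h_f\one_{\{f=1\}},\qquad h_f^-=h_f\one_{\{f=-1\}},
\]
in terms of which Talagrand stated his conjecture. There are now versions for biased measures \cite{IZ}, for quantum observables \cite{CL}, for higher derivatives \cite{HL} and under curvature conditions \cite{CCZ}. To our knowledge none of these works identifies an optimal constant.

\begin{question}
What is the best constant in Theorem \ref{thm:EG}, and which functions attain it?
\end{question}

Two related problems have been studied. The first ignores the influences. Let $a=\mu(f=1)\le1/2$. Following \cite{DIR}, Durcik, Ivanisvili, Roos and Xie \cite{DIRX} proved the sharp inequality $\E\sqrt{h_f^+}\ge a\sqrt{\log_2(1/a)}$. As $a\to0$ they also bound $\E\sqrt{h_f^-}$ below by nearly $2a\sqrt{\ln(1/a)}$, and they ask for its sharp behaviour. Adding the two bounds gives about $3.2\,a\sqrt{\ln(1/a)}$ for $\E\sqrt{h_f}$. Bobkov's inequality \cite{Bob} gives the constant $2\sqrt2$, while Hamming balls have the constant $4$.

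The second problem concerns the exponent $p=1$. Falik and Samorodnitsky \cite{FS} (see also Rossignol \cite{Ros}) proved
\begin{equation}\label{eq:FS}
I(f)\ge\frac12\Var(f)\ln\frac{\Var(f)}{M(f)} .
\end{equation}
This yields the KKL theorem with $c=\frac12-o(1)$, the best constant of which we are aware. They conjectured that $\ln$ can be replaced by $\log_2$ in \eqref{eq:FS}, and noted that this would give the optimal constant in the KKL theorem. They also showed that the analogue of \eqref{eq:FS} for real-valued functions is tight, so any improvement has to use that $f$ is Boolean.

\subsection{Our results}

Our main theorem answers the question in the regime of small variance. Throughout the paper, $(h,\kappa)$ stands for any one of the pairs
\begin{equation}\label{eq:pairs}
(h_f,\ 4),\qquad \big(h_f^+,\ 1/\sqrt{\ln2}\big),\qquad (h_f^-,\ 2).
\end{equation}

\begin{thm}\label{thm:main}
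Let $a=\mu(f=1)$, $\ell=\ln(1/a)$ and $L=\max\{\ell,\ln(a/M(f))\}$. Then
\[
\E\sqrt h\ge\kappa\,\big(1-13\,\ell^{-1/3}\big)\,a\sqrt L .
\]
Each of the three constants $\kappa$ is optimal as $a\to0$, even among monotone functions for which $L/\ell$ tends to a prescribed limit in $[1,\infty]$.
\end{thm}

The extremal functions are unions of Hamming balls for $h_f$ and $h_f^-$, and the Tribes functions of \cite{BL} for $h_f^+$. By Jensen's inequality on $\{f=1\}$, the theorem also gives $\E(h_f^+)^p\ge(1-o(1))\,a\,(L/\ln2)^p$ for $1/2\le p\le1$, and Tribes again show that this is sharp. In terms of the variance we get the following.

\begin{cor}\label{cor:main}
As $\Var(f)\to0$, uniformly in $n$ and $f$,
\begin{align}
\E\sqrt{h_f}&\ge(1-o(1))\,\Var(f)\sqrt{\ln\max\{1/\Var(f),\ \Var(f)/M(f)\}},\label{eq:sharp}\\
\E\sqrt{h_f}&\ge\big(2^{-1/2}-o(1)\big)\Var(f)\sqrt{\ln(2+e/M(f))}.\label{eq:sharp2}
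\end{align}
Both constants are optimal.
\end{cor}

\begin{proof}
Replacing $f$ by $-f$ if necessary, we have $a\to0$ and $\Var(f)\sim4a$, which gives \eqref{eq:sharp}. Since $2L\ge\ell+\ln(a/M(f))=\ln(1/M(f))$, we have $\ln(2+e/M(f))\le2L+2$, which gives \eqref{eq:sharp2}. The examples are in Appendix \ref{app:ex}.
\end{proof}

Some restriction on the variance is necessary, since balanced Tribes violate \eqref{eq:sharp} by a constant factor. We do not determine the best constant in Theorem \ref{thm:EG} at a fixed variance.

The next theorem needs no such restriction. It gives the optimal leading constant in \eqref{eq:tal}.

\begin{thm}\label{thm:tal}
Let $k_i=1+\log_2(1/\Inf_i(f))$. There is a universal $C$ such that
\[
\Var(f)\le\sum_{i:\,\Inf_i(f)>0}\big(2+Ck_i^{-1/4}\big)\frac{\Inf_i(f)}{k_i}.
\]
The constant $2$ is optimal.
\end{thm}

Hypercontractivity gives this bound with $\ln$ in place of $\log_2$. Changing the base is exactly what the conjecture of \cite{FS} asks for.

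\begin{cor}\label{cor:KKL}
If $k=\log_2(\Var(f)/M(f))\ge1$, then
\begin{equation}\label{eq:FSsharp}
I(f)\ge\Big(\frac12-Ck^{-1/4}\Big)\Var(f)\log_2\frac{\Var(f)}{M(f)} .
\end{equation}
Consequently, as $n\to\infty$, uniformly in $f$,
\[
\max_i\Inf_i(f)\ge\sqrt{\frac{M(f)}n}\ge\Big(\frac12-o(1)\Big)\Var(f)\,\frac{\log_2n}{n}.
\]
The constant $1/2$ is optimal in both statements.
\end{cor}

\begin{proof}
We may assume that $k$ is large. The coordinates with $\Inf_i(f)>k2^{-k}$ have total influence at most $M(f)2^k/k=\Var(f)/k$, and all others have $k_i\ge k-\log_2k$. Theorem \ref{thm:tal} therefore gives
\[
\Var(f)\le O(1/k)\,\Var(f)+\big(2+O(k^{-1/4})\big)I(f)/k,
\]
which implies \eqref{eq:FSsharp}. For the second statement we may assume $M(f)\le\Var(f)(\log_2n)^2/n$. Then $k\ge(1-o(1))\log_2n$, and we combine \eqref{eq:FSsharp} with $M(f)\ge I(f)^2/n$.
\end{proof}

This proves the conjecture of \cite{FS} up to a factor $1-o(1)$; we do not prove its exact form. For balanced functions, the lower bound on the largest influence rises from $0.5\ln n/n$ to about $0.721\ln n/n$, against $\ln n/n$ for balanced Tribes.

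We also record a simple strengthening of Theorem \ref{thm:EG} which holds at every variance. Let $\Inf_{(j)}(f)$ be the $j$-th largest influence, and put $W(f)=\max_jj\cdot\Inf_{(j)}(f)^2\le M(f)$.

\begin{prop}\label{prop:weak}
There is a universal $c>0$ such that $\E\sqrt{h_f}\ge c\,\Var(f)\sqrt{\ln(2+e/W(f))}$.
\end{prop}

\begin{proof}
Write $W=W(f)$. If $W\ge1$, Theorem \ref{thm:EG} suffices. If $W<1$ and $\E\sqrt{h_f}\ge W^{-1/4}$, the claim is immediate. In the remaining case,
\[
M(f)=\E\sum_{i\text{ pivotal}}\Inf_i(f)\le\E\sum_{j\le h_f}\sqrt{W/j}\le2\sqrt W\,\E\sqrt{h_f}\le2W^{1/4},
\]
and we apply Theorem \ref{thm:EG}.
\end{proof}

There are balanced functions with $M(f)\asymp1$ and $W(f)\to0$, and no symmetric norm of the influences essentially smaller than $\sqrt{W(f)}$ can be used (Appendix \ref{app:ex}).

Finally, the proof of Theorem \ref{thm:main} uses a noise sensitivity estimate for fractional moments. Let $F=\one_{\{f=1\}}$. Leave each coordinate free with probability $\eps$, fix the others at random, and let $F(Y)$ denote the mean of $F$ on the resulting subcube.

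\begin{thm}\label{thm:noise}
Let $a=\E F$ and $\Lambda=\ln(a/M(f))$. Suppose that $0<u\le\min\{\ln(1/a),\Lambda/2\}$, and let $\eps=u/(\Lambda-u)$. Then for every $0<s\le1$,
\[
\E F(Y)^{1+s}\le22\,a\,e^{-us/(1+s)} .
\]
\end{thm}

The case $s=1$ is essentially van Handel's form \cite{vH,IZ} of the Keller--Kindler inequality \cite{KK}. Interpolating from that case gives only $e^{-us/2}$, which would cost a factor $\sqrt2$ in Theorem \ref{thm:main}.

\subsection{Proof outline}

Given $g\ge0$, sample $x$ with probability proportional to $g(x)$ and reveal its coordinates in order. The $i$-th coordinate has a conditional bias $t_i$. When $g$ is concentrated on a set of measure $2^{-k}$, the chain rule for entropy forces $\sum t_i^2\ge(1-o(1))k$ along most paths. Equality requires $|t_i|\in\{0,1\}$, and this is the source of the base $2$. Tilting in this way is a discrete version of the F\"ollmer drift; see \cite{Leh}.

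For Theorem \ref{thm:main}, we use the biases to build a bounded vector field and test the gradient of $f$ against it. This gives the theorem with $\ell$ in place of $L$ (Proposition \ref{prop:small}). We then apply that bound on random subcubes, as in \cite{EKLM}; a similar localization appears in \cite{vH,IZ}. Those works take the noise just large enough to destroy a constant fraction of the variance. We take it $u\gg1$ times larger. Theorem \ref{thm:noise} with a small $s$ shows that a typical point of $\{f=1\}$ then lies in a subcube of density at most $e^{-(1-o(1))u}$. There the small-set bound is sharp, so no constant is lost.

For Theorem \ref{thm:tal}, we show that among small sets, subcubes asymptotically maximize the noise stability integrated over the noise parameter (Proposition \ref{prop:green}). The closest earlier result is Samorodnitsky's theorem \cite{Sam} that subcubes maximize the mean exit time of the random walk. We need to count returns to the set too, and Hamming balls are more stable than subcubes at some noise rates. The key point is that under the tilted measure, the conditional law of $g$ changes little in most steps. The restrictions of $g$ to $x_i=1$ and $x_i=-1$ then have nearly proportional distributions, and a two-point inequality gives the energy needed to pass between them.

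\section{Preliminaries}

The letters $c$ and $C$ denote positive universal constants, and $y_+=\max\{y,0\}$.

\subsection{Boolean functions}

We use the notation of \cite{OD}. A function $g:\cube\to\r@@t$\footnote{}\hspace{-0pt}%
\end{document}\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{-1,1\}^n}
% This is the complete paper. It replaces the truncated copy above.

\title{Optimal constants in the Eldan--Gross and\\ Kahn--Kalai--Linial inequalities}
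\author{}
\date{}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal leading constants in several inequalities between the boundary, the variance and the influences of a Boolean function. Writing $h_f$ for the sensitivity and $M(f)=\sum_i\Inf_i(f)^2$, we
\begin{enumerate}
\item Sharpen the Eldan--Gross inequality to
\[
\E\sqrt{h_f}\ge(1-o(1))\,\Var(f)\sqrt{\ln\max\Big\{\frac1{\Var(f)},\frac{\Var(f)}{M(f)}\Big\}}\qquad\text{as }\Var(f)\to0 .
\]
Unions of Hamming balls attain the constant $1$. We also find the optimal constants for the inner and outer boundaries.
\item Prove the asymptotic form of a conjecture of Falik and Samorodnitsky, with no restriction on the variance. It follows that some influence is at least $(\frac12-o(1))\Var(f)\frac{\log_2n}{n}$, which is the Kahn--Kalai--Linial theorem with its optimal constant. We obtain the optimal leading constant in Talagrand's influence inequality as well.
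\item Show that, at every variance, the $\ell^2$ norm of the influences in the Eldan--Gross inequality can be replaced by the weak $\ell^2$ norm.
\end{enumerate}
The main proofs reveal the coordinates one at a time under a tilted measure.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\mu$ be the uniform measure on $\cube$, and let $f:\cube\to\{-1,1\}$ be non-constant. A coordinate $i$ is \emph{pivotal} at $x$ if flipping it changes the value of $f$. The influence $\Inf_i(f)$ is the probability that $i$ is pivotal, and the sensitivity $h_f(x)$ is the number of pivotal coordinates at $x$. We write
\[
I(f)=\sum_i\Inf_i(f)=\E h_f,\qquad M(f)=\sum_i\Inf_i(f)^2 .
\]
Kahn, Kalai and Linial (KKL) \cite{KKL} proved that $\max_i\Inf_i(f)\ge c\,\Var(f)\ln n/n$, and Talagrand \cite{Tal94} refined this to
\begin{equation}\label{eq:tal}
\Var(f)\le C\sum_i\frac{\Inf_i(f)}{1+\ln(1/\Inf_i(f))}.
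\end{equation}
Talagrand also introduced the surface area $\E\sqrt{h_f}$ and bounded it below by $c\,\Var(f)\sqrt{\ln(e/\Var(f))}$ \cite{Tal93}. In \cite{Tal97} he conjectured a bound on the surface area which also captures the logarithmic gain of KKL. Eldan and Gross proved it.

\begin{thm}[\cite{EG}]\label{thm:EG}
There is a universal $c>0$ such that $\E\sqrt{h_f}\ge c\,\Var(f)\sqrt{\ln(2+e/M(f))}$.
\end{thm}

Their paper also treats the moments $\E h_f^p$ for $1/2\le p<1$. Shorter proofs were found by van Handel \cite{vH}, by Eldan, Kindler, Lifshitz and Minzer \cite{EKLM}, and by Ivanisvili and Zhang \cite{IZ}. The method of \cite{EKLM} also handles the inner and outer sensitivities
\[
h_f^+=h_f\one_{\{f=1\}},\qquad h_f^-=h_f\one_{\{f=-1\}};
\]
Talagrand stated his conjecture for the first of these. There are now versions for biased measures \cite{IZ}, for quantum observables \cite{CL}, for higher derivatives \cite{HL} and under curvature conditions \cite{CCZ}. To our knowledge none of these works identifies an optimal constant.

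\begin{question}
What is the best constant in Theorem \ref{thm:EG}, and which functions attain it?
\end{question}

Two related problems have been studied. The first ignores the influences. Let $a=\mu(f=1)\le1/2$. Following \cite{DIR}, Durcik, Ivanisvili, Roos and Xie \cite{DIRX} proved the sharp inequality $\E\sqrt{h_f^+}\ge a\sqrt{\log_2(1/a)}$. As $a\to0$ they also bound $\E\sqrt{h_f^-}$ below by nearly $2a\sqrt{\ln(1/a)}$, and they ask for its sharp behaviour. Adding the two bounds gives about $3.2\,a\sqrt{\ln(1/a)}$ for $\E\sqrt{h_f}$. Bobkov's inequality \cite{Bob} gives the constant $2\sqrt2$, while Hamming balls have the constant $4$.

The second problem concerns the exponent $p=1$. Falik and Samorodnitsky \cite{FS} (see also Rossignol \cite{Ros}) proved
\begin{equation}\label{eq:FS}
I(f)\ge\frac12\Var(f)\ln\frac{\Var(f)}{M(f)} .
\end{equation}
This yields the KKL theorem with $c=\frac12-o(1)$, the best constant of which we are aware. They conjectured that $\ln$ can be replaced by $\log_2$ in \eqref{eq:FS}, and noted that this would give the optimal constant in the KKL theorem. They also showed that the analogue of \eqref{eq:FS} for real-valued functions is tight, so any improvement has to use that $f$ is Boolean.

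\subsection{Our results}

Our main theorem answers the question in the regime of small variance. Throughout the paper, $(h,\kappa)$ stands for any one of the pairs
\begin{equation}\label{eq:pairs}
(h_f,\ 4),\qquad \big(h_f^+,\ 1/\sqrt{\ln2}\big),\qquad (h_f^-,\ 2).
\end{equation}

\begin{thm}\label{thm:main}
Let $a=\mu(f=1)$, $\ell=\ln(1/a)$ and $L=\max\{\ell,\ln(a/M(f))\}$. Then
\[
\E\sqrt h\ge\kappa\,\big(1-13\,\ell^{-1/3}\big)\,a\sqrt L .
\]
Each of the three constants $\kappa$ is optimal as $a\to0$, even among monotone functions for which $L/\ell$ tends to a prescribed limit in $[1,\infty]$.
\end{thm}

The extremal functions are unions of Hamming balls for $h_f$ and $h_f^-$, and the Tribes functions of \cite{BL} for $h_f^+$. By Jensen's inequality on $\{f=1\}$, the theorem also gives $\E(h_f^+)^p\ge(1-o(1))\,a\,(L/\ln2)^p$ for $1/2\le p\le1$, and Tribes again show that this is sharp. In terms of the variance we get the following.

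\begin{cor}\label{cor:main}
As $\Var(f)\to0$, uniformly in $n$ and $f$,
\begin{align}
\E\sqrt{h_f}&\ge(1-o(1))\,\Var(f)\sqrt{\ln\max\{1/\Var(f),\ \Var(f)/M(f)\}},\label{eq:sharp}\\
\E\sqrt{h_f}&\ge\big(2^{-1/2}-o(1)\big)\Var(f)\sqrt{\ln(2+e/M(f))}.\label{eq:sharp2}
\end{align}
Both constants are optimal.
\end{cor}

\begin{proof}
Replacing $f$ by $-f$ if necessary, we have $a\to0$ and $\Var(f)\sim4a$, which gives \eqref{eq:sharp}. Since $2L\ge\ell+\ln(a/M(f))=\ln(1/M(f))$, we have $\ln(2+e/M(f))\le2L+2$, which gives \eqref{eq:sharp2}. The examples are in Appendix \ref{app:ex}.
\end{proof}

Some restriction on the variance is necessary, since balanced Tribes violate \eqref{eq:sharp} by a constant factor. We do not determine the best constant in Theorem \ref{thm:EG} at a fixed variance.

The next theorem needs no such restriction. It gives the optimal leading constant in \eqref{eq:tal}.

\begin{thm}\label{thm:tal}
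Let $k_i=1+\log_2(1/\Inf_i(f))$. There is a universal $C$ such that
\[
\Var(f)\le\sum_{i:\,\Inf_i(f)>0}\big(2+Ck_i^{-1/4}\big)\frac{\Inf_i(f)}{k_i}.
\]
The constant $2$ is optimal.
\end{thm}

Hypercontractivity gives this bound with $\ln$ in place of $\log_2$. Changing the base is exactly what the conjecture of \cite{FS} asks for.

\begin{cor}\label{cor:KKL}
If $k=\log_2(\Var(f)/M(f))\ge1$, then
\begin{equation}\label{eq:FSsharp}
I(f)\ge\Big(\frac12-Ck^{-1/4}\Big)\Var(f)\log_2\frac{\Var(f)}{M(f)} .
\end{equation}
Consequently, as $n\to\infty$, uniformly in $f$,
\[
\max_i\Inf_i(f)\ge\sqrt{\frac{M(f)}n}\ge\Big(\frac12-o(1)\Big)\Var(f)\,\frac{\log_2n}{n}.
\]
The constant $1/2$ is optimal in both statements.
\end{cor}

\begin{proof}
We may assume that $k$ is large. The coordinates with $\Inf_i(f)>k2^{-k}$ have total influence at most $M(f)2^k/k=\Var(f)/k$, and all others have $k_i\ge k-\log_2k$. Theorem \ref{thm:tal} therefore gives
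\[
\Var(f)\le O(1/k)\,\Var(f)+\big(2+O(k^{-1/4})\big)I(f)/k,
\]
which implies \eqref{eq:FSsharp}. For the second statement we may assume $M(f)\le\Var(f)(\log_2n)^2/n$. Then $k\ge(1-o(1))\log_2n$, and we combine \eqref{eq:FSsharp} with $M(f)\ge I(f)^2/n$. Optimality is shown in Appendix \ref{app:ex}.
\end{proof}

This proves the conjecture of \cite{FS} up to a factor $1-o(1)$; we do not prove its exact form. For balanced functions, the lower bound on the largest influence rises from $0.5\ln n/n$ to about $0.721\ln n/n$, against $\ln n/n$ for balanced Tribes.

We also record a simple strengthening of Theorem \ref{thm:EG} which holds at every variance. Let $\Inf_{(j)}(f)$ be the $j$-th largest influence, and put $W(f)=\max_jj\cdot\Inf_{(j)}(f)^2\le M(f)$.

\begin{prop}\label{prop:weak}
There is a universal $c>0$ such that $\E\sqrt{h_f}\ge c\,\Var(f)\sqrt{\ln(2+e/W(f))}$.
\end{prop}

\begin{proof}
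Write $W=W(f)$. If $W\ge1$, Theorem \ref{thm:EG} suffices. If $W<1$ and $\E\sqrt{h_f}\ge W^{-1/4}$, the claim is immediate. In the remaining case,
\[
M(f)=\E\sum_{i\text{ pivotal}}\Inf_i(f)\le\E\sum_{j\le h_f}\sqrt{W/j}\le2\sqrt W\,\E\sqrt{h_f}\le2W^{1/4},
\]
and we apply Theorem \ref{thm:EG}.
\end{proof}

There are balanced functions with $M(f)\asymp1$ and $W(f)\to0$, and no symmetric norm of the influences essentially smaller than $\sqrt{W(f)}$ can be used (Appendix \ref{app:ex}).

Finally, the proof of Theorem \ref{thm:main} uses a noise sensitivity estimate for fractional moments. Let $F=\one_{\{f=1\}}$. Leave each coordinate free with probability $\eps$, fix the others at random, and let $F(Y)$ denote the mean of $F$ on the resulting subcube.

\begin{thm}\label{thm:noise}
Let $a=\E F$ and $\Lambda=\ln(a/M(f))$. Suppose that $0<u\le\min\{\ln(1/a),\Lambda/2\}$, and let $\eps=u/(\Lambda-u)$. Then for every $0<s\le1$,
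\[
\E F(Y)^{1+s}\le22\,a\,e^{-us/(1+s)} .
\]
\end{thm}

The case $s=1$ is essentially van Handel's form \cite{vH,IZ} of the Keller--Kindler inequality \cite{KK}. Interpolating from that case gives only $e^{-us/2}$, which would cost a factor $\sqrt2$ in Theorem \ref{thm:main}.

\subsection{Proof outline}

Given $g\ge0$, sample $x$ with probability proportional to $g(x)$ and reveal its coordinates in order. The $i$-th coordinate has a conditional bias $t_i$. When $g$ is concentrated on a set of measure $2^{-k}$, the chain rule for entropy forces $\sum t_i^2\ge(1-o(1))k$ along most paths. The cheapest way to achieve this is with $|t_i|\in\{0,1\}$, which is the source of the base $2$. Tilting in this way is a discrete version of the F\"ollmer drift; see \cite{Leh}.

For Theorem \ref{thm:main}, we use the biases to build a bounded vector field and test the gradient of $f$ against it. This gives the theorem with $\ell$ in place of $L$ (Proposition \ref{prop:small}). We then apply that bound on random subcubes, as in \cite{EKLM}; a similar localization appears in \cite{vH,IZ}. Those works take the noise just large enough to destroy a constant fraction of the variance. We take it $u\gg1$ times larger. Theorem \ref{thm:noise} with a small $s$ shows that a typical point of $\{f=1\}$ then lies in a subcube of density at most $e^{-(1-o(1))u}$. There the small-set bound is sharp, so no constant is lost.

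For Theorem \ref{thm:tal}, we show that among small sets, subcubes asymptotically maximize the noise stability integrated over the noise parameter (Proposition \ref{prop:green}). The closest earlier result is Samorodnitsky's theorem \cite{Sam} that subcubes maximize the mean exit time of the random walk. We need to count returns to the set too. The key point is that under the tilted measure, the conditional law of $g$ changes little in most steps. Away from the value $0$, the restrictions of $g$ to $x_i=1$ and $x_i=-1$ then have nearly proportional distributions, and a two-point inequality gives the energy needed to pass between them.

\section{Preliminaries}

The letters $c$ and $C$ denote positive universal constants, and $y_+=\max\{y,0\}$.

\subsection{Boolean functions}

We follow the notation of \cite{OD}. A function $g:\cube\to\mathbb{R}$ is identified with its multilinear extension $g(y)=\sum_S\hat g(S)\prod_{i\in S}y_i$. For $y\in[-1,1]^n$, the value $g(y)$ is the mean of $g$ under a product probability measure. We write $x^{\oplus i}$ for $x$ with its $i$-th coordinate flipped, $x^{i\to\theta}$ for $x$ with that coordinate set to $\theta$, and
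\[
\partial_ig(x)=\frac{g(x^{i\to1})-g(x^{i\to-1})}2,\qquad \cE(g)=\sum_i\E(\partial_ig)^2=\sum_S|S|\,\hat g(S)^2 .
\]
For $0\le\rho\le1$, the noise operator $T_\rho g(x)=g(\rho x)$ preserves positivity and satisfies Bonami's inequality $\|T_\rho g\|_2\le\|g\|_{1+\rho^2}$.

\subsection{Random restrictions}

Let $x$ be uniform, and let $R\subseteq[n]$ contain each coordinate independently with probability $\eps$. Define $Y\in\{-1,0,1\}^n$ by $Y_i=0$ for $i\in R$ and $Y_i=x_i$ otherwise. Then $g(Y)=\E[g(x)\mid Y]$.

The next lemma is a hypercontractive inequality for the erasure channel. Such inequalities are known \cite{NW,EWW}; Appendix \ref{app:proofs} has a proof of the form we need.

\begin{lem}\label{lem:erasure}
Let $g\ge0$, $0<s\le1$, $p=1+s$ and $q=1+(1-\eps)s$. Then $\E g(Y)^p\le\|g\|_q^p$. In particular, if $K\ge1$ and $g$ is supported on a set of measure at most $1/K$, then
\[
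\E g(Y)^p\le K^{-\eps s/p}\,\E g^p .
\]
\end{lem}

\section{The main tool: A tilted martingale}\label{sec:tool}

Fix $g\ge0$ which is not identically zero. Let $\cF_i$ be generated by $x_1,\dots,x_i$, and put $m_i=\E[g\mid\cF_i]$. We can write
\[
m_i=m_{i-1}(1+x_it_i),
\]
where $t_i\in[-1,1]$ is $\cF_{i-1}$-measurable; we set $t_i=0$ where $m_{i-1}=0$. Let $\Pp^*$ be the probability measure with density $g/m_0$, and let $\E^*$ be its expectation. For every $\cF_i$-measurable $Z$,
\begin{equation}\label{eq:tilt}
\E[m_iZ]=m_0\,\E^*Z,\qquad\text{and}\qquad \Pp^*[x_i=\pm1\mid\cF_{i-1}]=\frac{1\pm t_i}2 .
\end{equation}
The relative entropy of a bit with bias $t$ is
\[
\psi(t)=\frac{1+t}2\ln(1+t)+\frac{1-t}2\ln(1-t)=\sum_{j\ge1}\frac{t^{2j}}{2j(2j-1)} .
\]
The coefficients are positive and sum to $\psi(1)=\ln2$, so
\begin{equation}\label{eq:psi}
\frac{t^2}2\le\psi(t)\le\frac{t^2}2+\Big(\ln2-\frac12\Big)t^4\le t^2\ln2 .
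\end{equation}
Define
\[
D_i=\sum_{j\le i}\psi(t_j),\qquad N_i=\ln\frac{m_i}{m_0}-D_i,\qquad H=\E^*\ln\frac g{m_0}.
\]

\begin{lem}\label{lem:mart}
Under $\Pp^*$, the process $N_i$ is a martingale with $N_0=0$. Moreover $\E^*D_n=H$ and
\[
\E^*N_n^2\le\E^*\sum_it_i^2\le2H .
\]
\end{lem}

\begin{proof}
By \eqref{eq:tilt}, the increment $\ln(1+x_it_i)$ of $\ln m_i$ has conditional mean $\psi(t_i)$. This gives the first two claims. Since $(1+z)\ln^2(1+z)\le z^2$ for $z>-1$, its conditional second moment is at most $t_i^2$. Sum over $i$ and use \eqref{eq:psi}.
\end{proof}

\section{Proof of the sharp Eldan--Gross inequality}

We first prove an inequality for small sets. We then deduce Theorem \ref{thm:main} assuming Theorem \ref{thm:noise}, which is proved in Section \ref{sec:noise}.

\begin{prop}\label{prop:small}
Let $f:\cube\to\{-1,1\}$ have $a=\mu(f=1)>0$. For each pair in \eqref{eq:pairs},
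\[
\E\sqrt h\ge\kappa\,a\,\big(\sqrt{\ln(1/a)}-7\big).
\]
\end{prop}

For $h_f^+$ a better bound is known \cite{DIRX}; we include that case because the same proof covers it. The test vector field is built from the following weight, whose existence is checked in Appendix \ref{app:proofs}.

\begin{lem}\label{lem:weight}
There is a function $\omega:[-1,1]\to[0,\sqrt5]$ such that $(1+z)\,\omega(z)^2\le2\psi(z)$ for all $z$, and such that for $0\le t\le1$,
\[
t\big(\omega(t)+\omega(-t)\big)\ge4\psi(t),\qquad t\,\omega(t)\ge\frac{\psi(t)}{\sqrt{\ln2}},\qquad t\,\omega(-t)\ge2\psi(t).
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Put $\ell=\ln(1/a)$; we may assume $\ell>49$. Use the notation of Section \ref{sec:tool} with $g=\one_{\{f=1\}}$, so that $m_0=a$ and $H=\ell$. Let $z_i=x_it_i$ and
\[
S_i^\pm=\sum_{j\le i}\omega(z_j)^2\one_{\{\pm z_j>0\}} .
\]
Let $\sigma$ be the first $i$ at which $\max\{S_i^+,S_i^-\}>\ell$, with $\sigma=n$ if there is none. The event $\{i\le\sigma\}$ lies in $\cF_{i-1}$. The weights
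\[
w_i^\pm=\omega(z_i)\one_{\{\pm z_i>0\}}\one_{\{i\le\sigma\}}
\]
are $\cF_i$-measurable and satisfy $\sum_i(w_i^\pm)^2=S_\sigma^\pm\le\ell+5$ at every point of the cube.

We have $h_f^\pm(x)=\sum_i\big(\pm(g(x)-g(x^{\oplus i}))\big)_+^2$, so by Cauchy--Schwarz,
\[
\sqrt{(\ell+5)\,h_f^\pm(x)}\ge\pm\sum_iw_i^\pm\big(g(x)-g(x^{\oplus i})\big).
\]
Also $\E[g(x)-g(x^{\oplus i})\mid\cF_i]=2m_{i-1}z_i$. Averaging over $x_i$ and using \eqref{eq:tilt}, we get
\[
\sqrt{\ell+5}\;\E\sqrt{h_f^\pm}\ge\sum_i\E\big[\one_{\{i\le\sigma\}}m_{i-1}|t_i|\,\omega(\pm|t_i|)\big]=a\,\E^*\sum_{i\le\sigma}|t_i|\,\omega(\pm|t_i|).
\]
Since $\sqrt{h_f}=\sqrt{h_f^+}+\sqrt{h_f^-}$, Lemma \ref{lem:weight} gives, for each of the three pairs,
\begin{equation}\label{eq:gain}
\sqrt{\ell+5}\;\E\sqrt h\ge\kappa\,a\,\E^*D_\sigma .
\end{equation}

It remains to bound $\E^*D_\sigma$ from below. Under $\Pp^*$, the $i$-th increment of $S^\pm$ lies in $[0,5]$ and has conditional mean
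\[
\frac{1\pm|t_i|}2\,\omega(\pm|t_i|)^2\le\psi(t_i).
\]
Hence $S_i^\pm\le D_i+N_i^\pm$, where $N^\pm$ is a $\Pp^*$-martingale starting at $0$ with $\E^*(N_n^\pm)^2\le5\ell$. At time $\sigma$, either $S_\sigma^+>\ell$, or $S_\sigma^->\ell$, or $\sigma=n$. In the last case $D_\sigma+N_\sigma=\ln(m_n/a)=\ell$ almost surely under $\Pp^*$. In all cases,
\[
D_\sigma\ge\ell-|N_\sigma|-|N_\sigma^+|-|N_\sigma^-| .
\]
By Lemma \ref{lem:mart} and optional stopping, $\E^*D_\sigma\ge\ell-(\sqrt2+2\sqrt5)\sqrt\ell\ge\ell-6\sqrt\ell$. For $\ell>49$ we have $(\ell-6\sqrt\ell)/\sqrt{\ell+5}\ge\sqrt\ell-7$, so \eqref{eq:gain} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\ell>13^3$. Let $\Lambda=\ln(a/M(f))$. If $\Lambda\le\ell$, the claim follows from Proposition \ref{prop:small}. So suppose that $L=\Lambda>\ell$, and set
\[
u=\ell^{2/3},\qquad s=u^{-1/2},\qquad\eps=\frac u{\Lambda-u}.
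\]
These parameters satisfy the hypotheses of Theorem \ref{thm:noise}.

Let $h^R(x)$ be defined like $h(x)$, but counting only coordinates in $R$. Then $\E[h^R\mid x]=\eps h(x)$, so $\E\sqrt{h^R}\le\sqrt\eps\,\E\sqrt h$. Given $Y$, the point $x$ is uniform on a subcube, $h^R$ is the corresponding sensitivity of the restricted function, and $\{f=1\}$ has density $F(Y)$ there. Put $\xi=\ln(1/F(Y))$, and let $\tilde\E$ denote expectation with respect to the density $F(Y)/a$. Applying Proposition \ref{prop:small} on each subcube with $F(Y)>0$ gives
\begin{equation}\label{eq:local}
\sqrt\eps\;\E\sqrt h\ge\kappa\,a\,\big(\tilde\E\sqrt\xi-7\big).
\end{equation}
By Theorem \ref{thm:noise},
\[
\tilde\E e^{s(u-\xi)}\le22\,e^{us-us/(1+s)}\le22\,e^{us^2}=22e .
\]
Jensen's inequality then gives $s\,\tilde\E(u-\xi)_+\le\ln(1+22e)<5$. Since $\sqrt\xi\ge\sqrt u-(u-\xi)_+/\sqrt u$, we obtain $\tilde\E\sqrt\xi\ge\sqrt u-5$. Substituting in \eqref{eq:local},
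\[
\E\sqrt h\ge\kappa\,a\Big(1-\frac{12}{\sqrt u}\Big)\sqrt{\Lambda-u}\ge\kappa\,a\,\big(1-12\ell^{-1/3}\big)\big(1-\ell^{-1/3}\big)\sqrt\Lambda .
\]
This proves the inequality. Optimality is shown in Appendix \ref{app:ex}.
\end{proof}

\section{Talagrand's influence inequality and its optimal constant}

The main step is an inequality of logarithmic Sobolev type. It has $\log_2$ in place of $\ln$, at the price of replacing $g^2/2$ by its tangent $g-\frac12$.

\begin{prop}\label{prop:LS}
Let $g\ge0$ be not identically zero, and let $H=\E^*\ln(g/\E g)$. Then
\[
\cE(g)\ge\E\Big[\Big(g-\frac12\Big)_+\log_2\frac g{\E g}\Big]-3\sqrt H\;\E g .
\]
\end{prop}

\begin{proof}
For real $y,y'$ and $0\le t\le1$, the inequality $A_+-B_+\le(A-B)_+$ gives
\begin{equation}\label{eq:twopoint}
\frac t2\int_0^1\Big[\Big(y-\frac{1+t}2v\Big)_+-\Big(y'-\frac{1-t}2v\Big)_+\Big]dv\le\frac t2\int_0^1(y-y'-tv)_+\,dv\le\frac{(y-y')^2}4 .
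\end{equation}
For $0\le\lambda\le1$ define
\[
Z_i^\lambda=\frac{\E[(g-\lambda)_+\mid\cF_i]}{m_i},
\]
with $Z_i^\lambda=0$ where $m_i=0$. For fixed $\lambda$, this is a $[0,1]$-valued martingale under $\Pp^*$. For fixed $i$, it is convex in $\lambda$. Put
\[
v_i^2=\int_0^1\E^*\big[(Z_i^\lambda-Z_{i-1}^\lambda)^2\mid\cF_{i-1}\big]\,d\lambda .
\]
Martingale increments are orthogonal, and a $[0,1]$-valued variable has variance at most $1/4$. Hence
\begin{equation}\label{eq:v}
\E^*\sum_iv_i^2\le\frac14 .
\end{equation}

Fix $i$ and an atom of $\cF_{i-1}$ on which $m_{i-1}>0$. Write $t_i=\theta t$ with $\theta\in\{-1,1\}$ and $t\ge0$. Let $Z_{i-1}^\lambda+\Delta_\pm^\lambda$ be the value of $Z_i^\lambda$ when $x_i=\pm\theta$. Then
\[
\E\big[(g(x^{i\to\pm\theta})-\lambda)_+\mid\cF_{i-1}\big]=m_{i-1}(1\pm t)\big(Z_{i-1}^\lambda+\Delta_\pm^\lambda\big).
\]
Apply \eqref{eq:twopoint} with $y=g(x^{i\to\theta})$ and $y'=g(x^{i\to-\theta})$, take conditional expectations, and substitute $\lambda=(1\pm t)v/2$ in the two terms. This gives
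\[
\frac{\E[(\partial_ig)^2\mid\cF_{i-1}]}{m_{i-1}}\ge t\int_{\frac{1-t}2}^{\frac{1+t}2}Z_{i-1}^\lambda\,d\lambda+t\int_0^{\frac{1+t}2}\Delta_+^\lambda\,d\lambda-t\int_0^{\frac{1-t}2}\Delta_-^\lambda\,d\lambda .
\]
When $t=1$ the branch $x_i=-\theta$ has no mass and contributes zero, so the formula remains valid. By convexity, the first term is at least $t^2Z_{i-1}^{1/2}$. By Cauchy--Schwarz and \eqref{eq:tilt}, the other two have total absolute value at most
\[
t\sum_\pm\Big(\frac{1\pm t}2\int_0^1(\Delta_\pm^\lambda)^2\,d\lambda\Big)^{1/2}\le\sqrt2\,t\,v_i .
\]
Multiply by $m_{i-1}$, take expectations and sum over $i$. Since $t_i$ is $\cF_{i-1}$-measurable, $\E^*[t_i^2Z_{i-1}^{1/2}]=\E^*[t_i^2Z_n^{1/2}]$. Using \eqref{eq:v} and Lemma \ref{lem:mart} for the error term, we get
\begin{equation}\label{eq:energy}
\frac{\cE(g)}{m_0}\ge\E^*\Big[Z_n^{1/2}\sum_it_i^2\Big]-\sqrt2\,\E^*\sum_i|t_i|v_i\ge\E^*\Big[Z_n^{1/2}\sum_it_i^2\Big]-\sqrt H .
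\end{equation}
Here $Z_n^{1/2}=(g-\frac12)_+/g$ is the value at level $\lambda=1/2$.

By \eqref{eq:psi},
\[
\sum_it_i^2\ge\frac{D_n}{\ln2}=\log_2\frac g{m_0}-\frac{N_n}{\ln2}.
\]
As $\E^*N_n=0$ and $|Z_n^{1/2}-\frac12|\le\frac12$, Lemma \ref{lem:mart} gives $|\E^*[Z_n^{1/2}N_n]|\le\sqrt{H/2}$. Substituting in \eqref{eq:energy} proves the claim, because $1+1/(\sqrt2\ln2)<3$.
\end{proof}

For $B\subseteq\cube$, define
\[
\Gamma(B)=\int_0^1\E\big[\one_B\,T_\rho\one_B\big]\,d\rho=\sum_S\frac{\widehat{\one_B}(S)^2}{|S|+1}.
\]
A subcube of codimension $k$ has $\Gamma(B)\sim2\mu(B)/k$. Asymptotically, no set does better.

\begin{prop}\label{prop:green}
If $\mu(B)=2^{-k}$ for a real $k\ge0$, then
\[
\Gamma(B)\le\big(2+C(k+1)^{-1/4}\big)\frac{\mu(B)}{k+1}.
\]
\end{prop}

\begin{proof}
Write $\beta=\mu(B)$. Since $\Gamma(B)\le\beta$, we may assume that $k$ is large. It suffices to show that $X=k\,\Gamma(B)/(2\beta)$ is at most $1+O(k^{-1/4})$.

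Let $G=\int_0^1T_\rho\one_B\,d\rho$. Then $0\le G\le1$ and $\hat G(S)=\widehat{\one_B}(S)/(|S|+1)$, so
\[
\E[\one_BG]=\Gamma(B),\qquad\cE(G)\le\Gamma(B).
\]
By Bonami's inequality and the bound $\frac1{1+\rho^2}\ge\frac12+\frac{1-\rho}2$,
\[
\|G\|_2\le\int_0^1\beta^{1/(1+\rho^2)}\,d\rho\le\frac{2\sqrt\beta}{k\ln2}.
\]
Put $\eta=k^{-1/4}$ and $g=(\frac k2G-\eta)_+$. If $g$ vanishes identically, then $X\le\eta$ and we are done. Otherwise, we record three estimates:
\[
\cE(g)\le\frac k2X\beta,\qquad\E\Big(g-\frac12\Big)_+\ge\Big(X-\frac12-\eta\Big)\beta,\qquad\E g\le\frac{\E(kG/2)^2}{4\eta}\le k^{1/4}\beta .
\]
The first holds because truncation does not increase $\cE$. The second follows by integrating over $B$ only. The third uses $(y-\eta)_+\le y^2/(4\eta)$.

By the third estimate, on $\{g>1/2\}$ we have $\log_2(g/\E g)\ge k'$, where $k'=k-1-\frac14\log_2k$. Also $g\le k$, so $H\le\ln(k/\E g)$. The function $y\sqrt{\ln(k/y)}$ increases on $(0,1]$, and therefore
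\[
\sqrt H\;\E g\le k^{1/4}\beta\,\sqrt{k\ln2+\ln k}\le k^{3/4}\beta .
\]
Proposition \ref{prop:LS} now gives
\[
\frac k2X\ge k'\Big(X-\frac12-\eta\Big)-3k^{3/4}.
\]
Hence $X(k'-k/2)\le k/2+4k^{3/4}$, and so $X\le1+O(k^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tal}]
Let $B_i=\{\partial_if\ne0\}$. Then $|\partial_if|=\one_{B_i}$ and $\mu(B_i)=\Inf_i(f)$. Since $T_\rho$ preserves positivity,
\[
\Var(f)=\sum_i\sum_{S\ni i}\frac{\hat f(S)^2}{|S|}=\sum_i\int_0^1\E\big[\partial_if\;T_\rho\partial_if\big]\,d\rho\le\sum_i\Gamma(B_i).
\]
Apply Proposition \ref{prop:green} to each non-empty $B_i$. Optimality is shown in Appendix \ref{app:ex}.
\end{proof}

\section{Proof of Theorem \ref{thm:noise}}\label{sec:noise}

As in \cite{FS,Ros,vH}, we apply a functional inequality to each martingale difference separately. Differences are not orthogonal in $L^{1+s}$, so we work with the increments of the $(1+s)$-th moment. The convexity we use is the one behind the inequalities of Lata{\l}a and Oleszkiewicz \cite{LO}.

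Let $p=1+s$. For $|t|\le1$ we have
\begin{equation}\label{eq:binom}
\frac{(1+t)^p+(1-t)^p}2-1=\sum_{j\ge1}\binom p{2j}t^{2j}.
\end{equation}
The coefficients are non-negative. The first is at least $s/2$, and their sum is $2^s-1\le s$. Thus for $|b|\le m$,
\begin{equation}\label{eq:breg}
\frac s2\,m^{s-1}b^2\le\frac{(m+b)^p+(m-b)^p}2-m^p\le s\,m^{s-1}b^2,
\end{equation}
where $m^{s-1}b^2$ is read as $0$ when $m=0$.

Use the notation of Section \ref{sec:tool} with $g=F$, and put
\[
b_i=m_{i-1}t_i=\E[\partial_iF\mid\cF_{i-1}],\qquad\phi_i=m_{i-1}|t_i|^{2/p}.
\]
Then $m_i=m_{i-1}+x_ib_i$, $\phi_i^p=m_{i-1}^{s-1}b_i^2$ and $\E|b_i|\le\Inf_i(f)/2$.

\begin{lem}\label{lem:phi}
For every $0<\tau\le1$,
\[
\E F(Y)^p\le a^p+s\sum_i\E\phi_i(Y)^p,\qquad s\sum_i\E\phi_i^p\le2a,\qquad s\sum_i\E\big[\phi_i^p\one_{\{m_{i-1}<\tau\}}\big]\le8a\tau^s .
\]
\end{lem}

\begin{proof}
We have $m_i(Y)=m_{i-1}(Y)+Y_ib_i(Y)$, where $Y_i$ is symmetric and independent of $m_{i-1}(Y)$ and $b_i(Y)$. By \eqref{eq:breg},
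\[
\E m_i(Y)^p-\E m_{i-1}(Y)^p\le s\,\E\big[m_{i-1}(Y)^{s-1}b_i(Y)^2\big].
\]
On the cube, $|b_i|=\phi_i^{p/2}m_{i-1}^{1-p/2}$. H\"older's inequality conditionally on $Y$ gives $|b_i(Y)|\le\phi_i(Y)^{p/2}m_{i-1}(Y)^{1-p/2}$, that is, $m_{i-1}(Y)^{s-1}b_i(Y)^2\le\phi_i(Y)^p$. Summing over $i$ proves the first claim.

The lower bound in \eqref{eq:breg} gives $\frac s2\sum_i\E\phi_i^p\le\E F^p-a^p\le a$, which is the second claim.

For the third, let $\Phi(y)=y^p$ on $[0,2\tau]$, continued by its tangent line. Since $\Phi$ is convex, $\E[\Phi(m_i)-\Phi(m_{i-1})\mid\cF_{i-1}]$ is always non-negative. When $m_{i-1}<\tau$ we have $m_i\le2\tau$, and this quantity is at least $\frac s2\phi_i^p$. Therefore
\[
\frac s2\sum_i\E\big[\phi_i^p\one_{\{m_{i-1}<\tau\}}\big]\le\E\Phi(F)=a\,\Phi(1)\le a\,p\,(2\tau)^s\le4a\tau^s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noise}]
Set $\tau=e^{-u}$ and $K=e^{\Lambda-u}\ge1$, so that $K^\eps=e^u$ and $K\,M(f)=a\tau$. Let $U_i=\{|b_i|>K\,\Inf_i(f)\}$. By Markov's inequality, $\mu(U_i)\le1/K$. Split $\phi_i=\phi_i'+\phi_i''$, where $\phi_i'=\phi_i\one_{U_i}$.

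The first part has small support, so Lemmas \ref{lem:erasure} and \ref{lem:phi} give
\[
s\sum_i\E\phi_i'(Y)^p\le K^{-\eps s/p}\,s\sum_i\E\phi_i^p\le2a\,e^{-us/p}.
\]
For the second part, Jensen's inequality gives $\E\phi_i''(Y)^p\le\E(\phi_i'')^p$. On $U_i^c\cap\{m_{i-1}\ge\tau\}$ we have $\phi_i^p\le\tau^{s-1}K\,\Inf_i(f)\,|b_i|$, and the set $\{m_{i-1}<\tau\}$ is handled by Lemma \ref{lem:phi}. Hence
\[
s\sum_i\E\phi_i''(Y)^p\le\frac12\tau^{s-1}K\,M(f)+8a\tau^s=\frac{17}2\,a\,e^{-us}.
\]
Finally, $\phi_i(Y)^p\le2\phi_i'(Y)^p+2\phi_i''(Y)^p$ and $a^p\le ae^{-us}$. The first claim of Lemma \ref{lem:phi} now gives
\[
\E F(Y)^p\le18\,a\,e^{-us}+4a\,e^{-us/p}\le22\,a\,e^{-us/p}.\qedhere
\]
\end{proof}

\appendix

\section{Appendix 1: Extremal examples}\label{app:ex}

\paragraph{Theorem \ref{thm:main} and Corollary \ref{cor:main}.}
We use two monotone building blocks $f_0$, each with $\beta=\mu(f_0=1)\to0$.

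The first is a subcube of codimension $w$. Here $\beta=2^{-w}$, $\E\sqrt{h_{f_0}^+}=\beta\sqrt w$ and $M(f_0)=4w\beta^2$.

The second is the Hamming ball $\{\sum_{i\le N}x_i\ge z\sqrt N\}$. Let $\varphi$ be the standard Gaussian density, and let $N\to\infty$ with $z$ fixed. By the local limit theorem, each of the two boundary layers has measure $\sim2\varphi(z)/\sqrt N$, and its points have sensitivity $\sim N/2$. So $\E\sqrt{h_{f_0}^\pm}\to\sqrt2\,\varphi(z)$ and $M(f_0)\to4\varphi(z)^2$. Letting $z\to\infty$ slowly, we have $\varphi(z)\sim\beta\sqrt{2\ln(1/\beta)}$, and hence $\E\sqrt{h_{f_0}^\pm}\sim2\beta\sqrt{\ln(1/\beta)}$.

In both cases $M(f_0)\asymp\beta^2\ln(1/\beta)$. Let $f$ be the OR of $r$ copies of $f_0$ on disjoint sets of coordinates, where $r\beta\to0$. Then $a\sim r\beta$. Each influence is multiplied by $(1-\beta)^{r-1}\to1$, so $M(f)\sim rM(f_0)$ and $L\sim\ln(1/\beta)$. A coordinate pivotal for $f$ is pivotal for its own block, and that block then has the same value as $f$. Therefore $\E\sqrt{h_f^\pm}\le r\,\E\sqrt{h_{f_0}^\pm}$.

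This gives $\E\sqrt h\le(\kappa+o(1))\,a\sqrt L$, using subcubes for $h_f^+$ and balls for $h_f$ and $h_f^-$. The choice of $r$ gives $L/\ell$ any limit in $[1,\infty]$. For a single ball, $\ln(1/M(f))\sim2\ell$, so \eqref{eq:sharp2} is also sharp.

\paragraph{Theorem \ref{thm:tal} and Corollary \ref{cor:KKL}.}
That Tribes of small measure are the right example was pointed out by Sarkar; see \cite{FS}. Take $r=\lfloor2^w/w\rfloor$ subcubes of codimension $w$, so that $n=rw$. Then $\Inf_i(f)\sim2^{1-w}$ and $\Var(f)\sim4r2^{-w}$, while $k_i$, $k$ and $\log_2n$ are all asymptotic to $w$. Thus $I(f)\sim\frac12\Var(f)\,w$, and each of the bounds is asymptotically an equality.

\paragraph{Balanced functions.}
Take instead $r\sim2^w\ln2$, so that $\Var(f)\to1$ and $\ln(1/M(f))\sim w\ln2$. Exactly one tribe is satisfied with probability tending to $\frac12\ln2$. So $\E\sqrt{h_f^+}\sim\frac12\sqrt w\ln2$ and $\E h_f^-=\E h_f^+\sim\frac12w\ln2$. By Cauchy--Schwarz, $\E\sqrt{h_f^-}\le(\frac12+o(1))\sqrt{w\ln2}$. The ratio of $\E\sqrt{h_f}$ to $\sqrt{\ln(1/M(f))}$ is therefore at most $\frac12(1+\sqrt{\ln2})+o(1)<0.92$.

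\paragraph{Proposition \ref{prop:weak}.}
For odd $r$, let $f$ be the majority of $r$ majorities on disjoint blocks of sizes $3,9,\dots,3^r$. The $j$-th block has influences of order $(r3^j)^{-1/2}$, so $M(f)\asymp1$ and $W(f)\asymp1/r$.

Now suppose that the inequality holds with $W(f)$ replaced by the square of a monotone, permutation-invariant norm of the influence vector, defined on finitely supported sequences. Majority on $j$ bits has bounded surface area and influences of order $j^{-1/2}$. So a vector of $j$ ones has norm at least $c\sqrt j$, and by monotonicity the norm of the influence vector is at least $c\sqrt{W(f)}$.

\section{Appendix 2: Postponed proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:erasure}]
Let $n=1$. By homogeneity, take $g(x)=1+tx$ with $|t|\le1$. Since $1\le q\le p\le2$ and $q-1=(1-\eps)(p-1)$,
\[
\frac pq\binom q{2j}=\frac{p(q-1)}{(2j)!}\prod_{l=2}^{2j-1}(l-q)\ge(1-\eps)\binom p{2j}.
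\]
By \eqref{eq:binom} and Bernoulli's inequality,
\[
\E g(Y)^p=1+(1-\eps)\sum_{j\ge1}\binom p{2j}t^{2j}\le\Big(1+\sum_{j\ge1}\binom q{2j}t^{2j}\Big)^{p/q}=\|g\|_q^p .
\]
For general $n$, write $Y=(Y',Y_n)$. The one-dimensional case, Minkowski's inequality and induction give, in that order,
\[
\E g(Y)^p\le\E_{Y'}\big(\E_{x_n}g(Y',x_n)^q\big)^{p/q}\le\Big(\E_{x_n}\big(\E_{Y'}g(Y',x_n)^p\big)^{q/p}\Big)^{p/q}\le\|g\|_q^p .
\]
If the support has measure at most $1/K$, H\"older's inequality gives $\|g\|_q^p\le K^{-(p-q)/q}\,\E g^p$. Finally, $(p-q)/q\ge\eps s/p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
Let $\gamma=2^{-1/2}-\frac12$, and set
\[
P(z)=1-\frac z2+\gamma z^2,\qquad\omega(z)=\sqrt{2\psi(z)}\,P(z).
\]
On $[-1,1]$ the polynomial $P$ decreases from $1+2^{-1/2}$ to $2^{-1/2}$. Hence $\omega^2\le2\ln2\cdot(1+2^{-1/2})^2<5$.

By Taylor's formula, for $z>-1$,
\[
(1+z)^{-1/2}=1-\frac z2+z^2\cdot\frac34\int_0^1(1-v)(1+vz)^{-5/2}\,dv .
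\]
The factor multiplying $z^2$ decreases in $z$ and equals $\gamma$ at $z=1$. So $P(z)\le(1+z)^{-1/2}$ on $(-1,1]$, which gives $(1+z)\,\omega(z)^2\le2\psi(z)$.

Let $0\le t\le1$. Since $2\ln2-1\le2\gamma$, \eqref{eq:psi} gives $\sqrt{2\psi(t)}\le t(1+\gamma t^2)$. Therefore
\[
t\big(\omega(t)+\omega(-t)\big)=2t(1+\gamma t^2)\sqrt{2\psi(t)}\ge4\psi(t).
\]
As $\omega(-t)\ge\omega(t)$, this also gives $t\,\omega(-t)\ge2\psi(t)$. Lastly, $P(t)\ge2^{-1/2}$ and \eqref{eq:psi} give $t\,\omega(t)\ge t\sqrt{\psi(t)}\ge\psi(t)/\sqrt{\ln2}$.
\end{proof}

\end{document}
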